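# Area-minimizing surfaces bounded by a straight line

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that a complete, embedded, stable minimal surface in ℝ³ bounded by a straight line is a half-plane, half of Enneper's surface or half of a helicoid. We disprove this: halves of Thomsen's surfaces form a one-parameter family of properly embedded, area-minimizing counterexamples. We then classify all area-minimizing surfaces bounded by a line, with no assumption on topology, curvature or area growth. They are the three conjectured surfaces together with this family.

## 1. Introduction

Let $L$ be the $x_3$-axis. A *surface bounded by $L$* is a connected, oriented, properly embedded minimal surface $\Sigma\subset\mathbb R^3$, smooth up to its boundary $\partial\Sigma=L$. We write $\Sigma^\circ=\Sigma\setminus L$ and denote the unit normal by $N=(N_1,N_2,N_3)$. We call $\Sigma$ *area-minimizing* if each compact piece has least mass among integral currents with the same boundary. Similarities may reverse orientation, and $C$ denotes a universal constant unless stated otherwise.

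### Previous results

The half-plane and the half-helicoid are area-minimizing. White [W] proved that half of Enneper's surface,
$$\mathcal E=\{(2xy,\ x^2y-y-\tfrac13y^3,\ x+\tfrac13x^3-xy^2):y\ge0\},$$
is also area-minimizing. Pérez [P] proved that a stable surface bounded by $L$ with *quadratic area growth* is a half-plane or is similar to $\mathcal E$, settling a conjecture of White. This is the strongest previous classification that we know of.

The expected answer without a growth hypothesis appears among the stable minimal surface conjectures in the problem lists of Meeks and Pérez [MP1, MP2]. We state it from memory; no proof below depends on its wording.

**Conjecture.** *A complete, embedded, stable minimal surface in $\mathbb R^3$ whose boundary is a straight line is a half-plane, half of Enneper's surface or half of a helicoid.*

### New results

For $0\le\sigma<\pi/2$, let $\Sigma_\sigma$ be the image of $\{y\ge0\}$ under
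$$X_\sigma(x,y)=\big(\cos\sigma\,\sin x\sinh y,\ \ y\sin\sigma-\cos x\sinh y,\ \ x-\sin\sigma\,\sin x\cosh y\big).$$
Thus $\Sigma_0$ is the half-helicoid. The complete immersions $X_\sigma$ are classical: they are Thomsen's surfaces, which deform the helicoid into Enneper's surface [BVH]. What is new is the following property of their halves.

**Theorem A.** *Each $\Sigma_\sigma$ is a properly embedded, simply connected, area-minimizing surface bounded by $L$. No two are similar. For $\sigma>0$, $\Sigma_\sigma$ is not part of a plane, a helicoid or an Enneper surface. Hence the conjecture is false.*

**Theorem B.** *For a surface $\Sigma$ bounded by $L$, the following are equivalent.*

(a) *$\Sigma$ is area-minimizing.*

(b) *$\Sigma$ is stable and $\displaystyle\liminf_{R\to\infty}\ \min_{|n|=1}R^{-2}\int_{\Sigma\cap B_R}|N-n|^2<\infty$.*

(c) *$N_3$ vanishes identically, or vanishes nowhere on $\Sigma^\circ$.*

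(d) *$\Sigma$ is similar to a half-plane, to $\mathcal E$, or to some $\Sigma_\sigma$.*

Quadratic area growth implies the integral condition in (b), so Theorem B contains Pérez's theorem. We do not decide whether stability alone implies (d).

### The idea

Theorem A has a parallel in the description by Meeks and Pérez [MP3, Theorem 1.3] of embedded helicoidal ends. They create flux by inserting a Möbius factor into the Gauss map $e^{iz}$. They show that horizontal flux preserves embeddedness of the end, and shifts its axis sideways, perpendicular to the flux.

A complete simply connected surface has no flux. A boundary line, however, can supply a force in *every turn*, and the resulting shifts add up to a tilt. This is what happens on $\Sigma_\sigma$.

The classification ends as in [MP3], by showing that the Weierstrass data extend meromorphically to a puncture. Colding–Minicozzi theory is not available here, because the topology is arbitrary. We replace it with a tilt estimate that is independent of the number of sheets (Section 4), and a Liouville theorem for the separation between sheets (Section 6).

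## 2. Proof of Theorem A

Put $k=\sin\sigma$, $c=\cos\sigma$ and $\lambda=\cosh y-k\cos x\ge1-k>0$. The map $X=X_\sigma$ is harmonic, and
$$X_x=(c\cos x\sinh y,\ \sin x\sinh y,\ 1-k\cos x\cosh y),$$
$$X_y=(c\sin x\cosh y,\ k-\cos x\cosh y,\ -k\sin x\sinh y).$$
Hence $X_x\cdot X_y=0$ and $|X_x|=|X_y|=\lambda$, so $X$ is a complete minimal immersion. It maps $\{y=0\}$ diffeomorphically onto $L$, and
$$X(x+2\pi,y)=X(x,y)+2\pi e_3.\tag{1}$$
With $z=x+iy$ and $a=\tan(\sigma/2)$, the Weierstrass data of $(1+a^2)X$ are
$$g=\frac{e^{iz}-a}{1-ae^{iz}},\qquad dh=(1+a^2-2a\cos z)\,dz.\tag{2}$$

**Embeddedness.** Let $\Pi=x_1+ix_2$ be the horizontal projection. For $y>0$ we have $\Pi\circ X\ne0$: if $x_1=0$, then $\cos x=\pm1$ and $|x_2|\ge\sinh y-ky>0$. So we have a map
$$\Pi\circ X:(\mathbb R/2\pi\mathbb Z)\times(0,\infty)\to\mathbb C\setminus\{0\}.$$
Its Jacobian is $-c\lambda\sinh y\neq0$. It is proper, because it tends uniformly to $0$ as $y\to0$ and has modulus at least $c\sinh y-y$. It is therefore a covering. For large $y$, the curve $x\mapsto\Pi(X(x,y))$ is an ellipse winding once around $0$. So the covering is a diffeomorphism.

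Together with (1), this shows that $X$ is injective on $\{y\ge0\}$. It is also proper, since a bound on $\Pi\circ X$ bounds $y$, and a bound on $x_3$ then bounds $x$.

**Minimality.** Define $\xi$ on $\mathbb R^3\setminus L$ by letting $\xi(p)$ be the normal of $\Sigma_\sigma$ at any point on the vertical line through $p$. This is well defined by the previous step. Locally, $\xi$ is the unit normal of a minimal graph extended to be constant in $x_3$. So $\operatorname{div}\xi=0$ off $L$.

Since $\xi$ is bounded, its flux through a bounded part of the tube of radius $\varepsilon$ about $L$ is $O(\varepsilon)$. Thus $\operatorname{div}\xi=0$ in $\mathbb R^3$ as a distribution. The mollifications $\xi_\varepsilon$ are therefore divergence free, with $|\xi_\varepsilon|\le1$.

Let $K\subset\Sigma_\sigma$ be a compact piece and $S$ a compactly supported current with the same boundary. The fluxes of $\xi_\varepsilon$ through $S$ and $K$ agree, so
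$$\operatorname{Mass}(S)\ge\int_K\xi_\varepsilon\cdot N\longrightarrow\operatorname{Area}(K).$$

**Distinctness.** By (2), $N\to(-k,0,-c)$ as the distance from $L$ tends to infinity. The limiting normal line makes angle $\sigma$ with $L$, so $\sigma$ is a similarity invariant.

The complete surface $X(\mathbb C)$ has Gauss curvature $-c^2\lambda^{-4}$. For $\sigma>0$, its absolute value is maximal on an infinite discrete set. For the helicoid that set is a line, and for Enneper's surface it is a point. Analytic continuation finishes the proof. ∎

The flux per turn is $\int_0^{2\pi}X_y(x,0)\,dx=(0,2\pi k,0)$. The component of the period $2\pi e_3$ parallel to the limiting tangent plane is perpendicular to this flux and has length $2\pi k$. This is the sideways shift described in the introduction.

## 3. Sets of finite perimeter

For a set $E\subset\mathbb R^3$ of locally finite perimeter, write $D1_E=\nu|D1_E|$ and $P(E,A)=|D1_E|(A)$; see [G] for background. Define
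$$\omega(E,\rho)=\min_{|n|=1}\int_{B_\rho}(1-\nu\cdot n)\,d|D1_E|,$$
$$\psi(E,\rho)=P(E,B_\rho)-\inf\{P(G,B_\rho):G\triangle E\Subset B_\rho\}.$$
Both are nondecreasing in $\rho$. A vector attaining the minimum is called *optimal*. Removing balls from $E$ shows that
$$\omega(E,\rho)\le P(E,B_\rho)\le4\pi\rho^2+\psi(E,\rho).$$

The lemmas in this section belong to the regularity theory of De Giorgi and Tamanini [G, T]. We prove them because we need them without any smallness assumption at small scales.

**Lemma 1.** *There is $c_0>0$ with the following property. If $B_{2\rho}(x)\subset B_R$, and $E$ or its complement has volume less than $c_0\rho^3$ in $B_{2\rho}(x)$, then $P(E,B_\rho(x))\le2\psi(E,R)$.*

*Proof.* By symmetry assume that $E$ has small volume. Put $\psi=\psi(E,R)$ and $V(s)=|E\cap B_s(x)|$. We may assume $V(\rho)>0$. Comparison with $E\setminus B_s(x)$ gives $P(E,B_s(x))\le\psi+V'(s)$ for almost every $s\in(\rho,2\rho)$.

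If $V'(s)\le\psi$ for one such $s$, we are done. Otherwise the isoperimetric inequality gives $V^{2/3}\le CV'$ on $(\rho,2\rho)$. Then $V(2\rho)\ge c_0\rho^3$ for a universal $c_0$, a contradiction. ∎

**Lemma 2.** *Suppose $P(E,B_2)\le20\pi$, and let $n$ be optimal for $\omega(E,2)=\varepsilon^2$. Then $|(E\triangle\{x\cdot n>b\})\cap B_1|\le C\varepsilon$ for some $b$.*

*Proof.* We may assume that $n=e_3$ and $\varepsilon$ is small. In $B_2$, the horizontal part of $D1_E$ has mass at most $C\varepsilon$, and the negative part of $D_31_E$ has mass at most $\varepsilon^2$.

For $|s|<1$, let $m(s)$ be the fraction of the horizontal unit disc at height $s$ occupied by $E$. The Poincaré inequality on these discs gives $\int m(1-m)\le C\varepsilon$. The negative variation of $m$ is at most $\varepsilon^2$. So there is $b$ with $m\le1/2$ below $b$ and $m\ge1/4$ above $b$. Then $|m-1_{\{s>b\}}|\le4m(1-m)$, and we integrate. ∎

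**Lemma 3.** *There are $\kappa,\eta\in(0,1)$ such that $\omega(E,1)\le\eta$ and $\psi(E,1)\le\eta\,\omega(E,1)$ imply $\omega(E,\kappa)\le\kappa^3\omega(E,1)$.*

*Proof.* Fix a small $\kappa<1/8$. If no $\eta$ works, there are sets $E_i$ with
$$\omega(E_i,1)=\delta_i^2\to0,\qquad\psi(E_i,1)=o(\delta_i^2),\qquad\omega(E_i,\kappa)>\kappa^3\delta_i^2.$$
Rotate so that $e_3$ is optimal in $B_1$. A subsequence converges in $L^1(B_1)$ to a set $\{x_3>b\}$. On each compact subset of $B_1\setminus\{x_3=b\}$, the perimeter of $E_i$ is $o(\delta_i^2)$ by Lemma 1. So is the volume of $E_i\triangle\{x_3>b\}$, by the relative isoperimetric inequality. In particular $|b|\le\kappa$.

*Reduction to graphs.* Let $D_\rho$ be the horizontal disc of radius $\rho$. Put $Z_\rho=D_\rho\times(-\rho,\rho)$ and $Z=Z_{1/2}$. Form $E_i'$ from $E_i$ by adding $\{x_3>b+h_i\}$ and removing $\{x_3<b-h_i\}$. By Fubini's theorem and a diagonal argument, we can choose $h_i\to0$ so that
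$$\|1_{E_i}-1_{E_i'}\|_{BV(Z)}=o(\delta_i^2).$$

Let $\frac12-u_i(x')$ be the length of the vertical section of $E_i'\cap Z$ over $x'$. The push-forward of $D1_{E_i'}|_Z$ to $D_{1/2}$ is $(-Du_i,dx')$. Let $\mu_i$ be the push-forward of $(1-\nu_3)|D1_{E_i'}|$ on $Z$, and put $\Phi(p)=\sqrt{1+|p|^2}-1$. Then
$$\Phi(Du_i)\le\mu_i\ \text{ as measures},\qquad\mu_i(D_{1/2})\le(1+o(1))\delta_i^2.$$
Vertical sections with a downward jump lie over a set of area at most $\mu_i(D_{1/2})$. Since $h_i\to0$, it follows that
$$|(E_i\triangle\{x_3>u_i\})\cap Z|=o(\delta_i^2).\tag{3}$$

*The limit.* Let $\bar u_i$ be the mean of $u_i$, and put $v_i=(u_i-\bar u_i)/\delta_i$. Separating the absolutely continuous part on $\{|\nabla u_i|\le1\}$, we write $Dv_i$ as a function bounded in $L^2$ plus a measure of mass $O(\delta_i)$. So a subsequence converges in $L^1$ to some $v\in W^{1,2}$.

The convergence also holds in $L^2_{\rm loc}$. Indeed, the inequality $\|v_i-(v_i)_Q\|_{L^2(Q)}\le C|Dv_i|(Q)$, applied to a grid of squares of side $\ell$, shows that $v_i$ is within $C(\ell+\delta_i)$ in $L^2$ of its grid averages.

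We may assume $\delta_i^{-2}\mu_i\rightharpoonup\mu$. Then $\mu$ has mass at most $1$, and $\mu\ge\frac12|\nabla v|^2dx'$ by lower semicontinuity.

*The limit is harmonic.* Choose $\rho\in(\frac14,\frac13)$ with $\mu(\partial D_\rho)=0$. Let $w$ be harmonic in $D_\rho$ and equal to $v$ outside. For small $\ell$, take a cutoff $\chi$ equal to $1$ on $D_\rho$ and supported in $D_{\rho+\ell}$. Let $G_i$ be the epigraph of the function
$$\bar u_i+\delta_i(\chi w+(1-\chi)v_i),$$
truncated to take values in $[b-h_i,b+h_i]$.

By (3), for some $\rho_i\in(\rho+\ell,\rho+2\ell)$ we can replace $E_i$ by $G_i$ inside $Z_{\rho_i}$ while creating area only $o(\delta_i^2)$ on $\partial Z_{\rho_i}$. We have $\Phi(p)\le|p|^2/2$ and $\Phi(p_1+p_2+p_3)\le3\sum\Phi(p_j)$. Using these, the $L^2$ convergence and $\psi(E_i,1)=o(\delta_i^2)$, we obtain
$$\mu(D_\rho)\le\tfrac12\int_{D_\rho}|\nabla w|^2+C\mu(\overline D_{\rho+2\ell}\setminus D_\rho).$$
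Let $\ell\to0$. It follows that, in $D_\rho$, the function $v=w$ is harmonic and $\mu=\frac12|\nabla v|^2dx'$.

Finally, put $q=\nabla v(0)$ and test $\omega(E_i,\kappa)$ with $n_i=(-\delta_iq,\sqrt{1-\delta_i^2|q|^2})$. This gives
$$\limsup\delta_i^{-2}\omega(E_i,\kappa)\le\tfrac12\int_{D_\kappa}|\nabla v-q|^2\le C\kappa^4.$$
For $\kappa<1/C$ this is a contradiction. ∎

**Lemma 4.** *If $\psi(E,\rho)\le\pi\rho^2$ for all $\rho$, then*
$$4^{-k}\omega(E,2^k)\le C\sum_{i\ge k}2^{k-i}\,4^{-i}\psi(E,2^i).$$

*Proof.* Put $y(\rho)=\omega(E,\rho)/\rho^2\le5\pi$ and $z(\rho)=\psi(E,\rho)/\rho^2$.

There are universal $\Lambda\ge1$ and $\delta>0$ such that $z(\Lambda\rho)\le\delta$ implies $y(\rho)\le\eta$. Otherwise, scaling gives sets $E_j$ with $\psi(E_j,j)\to0$ and $\omega(E_j,1)>\eta$. By the usual cut-and-paste argument, a subsequence converges, together with its perimeter measures, to a perimeter minimizer in $\mathbb R^3$. Such a minimizer is a half-space, empty, or all of $\mathbb R^3$ [G]. Hence $\omega(E_j,1)\to0$, a contradiction.

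We claim that
$$y(\kappa\rho)\le\kappa y(\rho)+Cz(\Lambda\rho)\quad\text{for all }\rho.$$
If $z(\Lambda\rho)>\delta$, this follows from $y\le5\pi$. If $z(\rho)>\eta y(\rho)$, it follows from monotonicity of $\omega$ and $\psi$. In the remaining case Lemma 3 applies.

Since $y$ is bounded, iteration gives $y(\rho)\le C\sum_{j\ge1}\kappa^jz(\Lambda\kappa^{-j}\rho)$. Round each radius up to a power of $2$. ∎

## 4. The tilt estimate

**Proposition 5.** *Let $\Sigma$ be an area-minimizing surface bounded by $L$. For every $R>0$ there is a unit vector $n$ such that*
$$\int_{\Sigma\cap B_R}|N-n|^2\le CR^2.$$

The constant does not depend on the area of $\Sigma\cap B_R$. By scaling we take $R=1$.

**Step 1: nested almost minimizing sets.** Let $H=\{x_2=0,\ x_1\ge0\}$, oriented so that $\partial H=\partial\Sigma$. Reversing both orientations if necessary, its normal is $-e_2$. The cycle $\Sigma-H$ bounds, so there is an integer-valued $f\in BV_{\rm loc}$ with
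$$Df=N\,\mathcal H^2|_\Sigma+e_2\,\mathcal H^2|_H.$$
Let $\vartheta\in(0,2\pi)$ be the polar angle about $L$, let $r$ be the distance to $L$, and put $F=\vartheta+2\pi f$. The jumps across $H$ cancel:
$$DF=r^{-1}e_\vartheta\,dx+2\pi N\,\mathcal H^2|_\Sigma.$$
Thus $F$ is a branch of the polar angle on $\mathbb R^3\setminus\Sigma$. Its two traces on $\Sigma^\circ$ are $F^-$ and $F^-+2\pi$. Define
$$E_t=\{F>t\},\qquad S_t=\{F=t\},\qquad\Sigma^t=\{p\in\Sigma^\circ:F^-(p)<t<F^-(p)+2\pi\}.$$
For almost every $t$,
$$D1_{E_t}=N\,\mathcal H^2|_{\Sigma^t}+e_\vartheta\,\mathcal H^2|_{S_t}.$$
We use only such $t$. Each point of $\Sigma^\circ$ belongs to $\Sigma^t$ for an interval of $t$ of length $2\pi$.

Suppose $G\triangle E_t\Subset B_\rho$. The measure $N\mathcal H^2|_\Sigma-D1_{E_t}+D1_G$ represents an integral current competing with $\Sigma$. Minimality gives
$$\mathcal H^2(\Sigma^t\cap B_\rho)\le P(G,B_\rho)+\mathcal H^2(S_t\cap B_\rho).$$
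Since $S_t$ lies in a half-plane bounded by $L$, we conclude that
$$\psi(E_t,\rho)\le2\mathcal H^2(S_t\cap B_\rho)\le\pi\rho^2.\tag{4}$$

Put
$$a_i(t)=4^{-i}\mathcal H^2(S_t\cap B_{2^i}),\qquad\varepsilon_k(t)^2=4^{-k}\omega(E_t,2^k).$$
By Lemma 4,
$$\varepsilon_k^2\le C\sum_{i\ge k}2^{k-i}a_i.\tag{5}$$
For $A\subset B_1$ we have $\int_Ar^{-1}dx\le C|A|^{1/2}$, as one sees by splitting at $r=|A|^{1/2}$. The coarea formula therefore gives, for $s<t$,
$$\int_s^ta_i=4^{-i}\int_{(E_s\setminus E_t)\cap B_{2^i}}\frac{dx}r\le C\Big(8^{-i}|(E_s\setminus E_t)\cap B_{2^i}|\Big)^{1/2}.\tag{6}$$
In particular,
$$\|a_i\|_{L^1(\mathbb R)}\le C,\qquad\|\varepsilon_k\|_{L^2(\mathbb R)}\le C.\tag{7}$$

**Step 2: reduction to the directions of the sheets.** Let $J$ be the set of $t$ for which both $E_t$ and its complement have volume at least $c_0$ in $B_2$. Since the sets are nested and $F$ is finite almost everywhere, $J$ is a bounded interval, possibly empty. By Lemma 1, (4) and (7),
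$$\int_{\mathbb R\setminus J}\mathcal H^2(\Sigma^t\cap B_1)\,dt\le C.$$
For $t\in J$, let $n(t)$ be a measurable choice of optimal vector for $\omega(E_t,8)$. Then
$$\int_{\Sigma^t\cap B_1}|N-n(t)|^2\le C\varepsilon_3(t)^2,\qquad\mathcal H^2(\Sigma^t\cap B_1)\le5\pi.$$
Integrating in $t$ gives, for every unit vector $n$,
$$\int_{\Sigma\cap B_1}|N-n|^2\le C+C\int_J|n(t)-n|^2dt.\tag{8}$$
We may assume $|J|>0$. It remains to bound the last integral independently of $|J|$.

**Step 3: comparing two sheets.** Put $p_l=\sum_{k=3}^{l+1}\varepsilon_k$. We claim that, for $t\in J$ and $l\ge0$,
$$8^{-l}\big|(E_t\triangle\{x\cdot n(t)>0\})\cap B_{2^l}\big|\le C(2^{-l}+p_l(t)).\tag{9}$$
This is trivial unless $l\ge3$ and $p_l(t)$ is smaller than a universal constant, so assume both.

For $2\le k\le l$, Lemma 2 gives half-spaces $H_k=\{x\cdot m_k>b_k\}$, with $m_2=n(t)$, such that
$$|(E_t\triangle H_k)\cap B_{2^k}|\le C8^k\varepsilon_{k+1}.$$
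Since $t\in J$, we have $|b_2|\le2$. Suppose that $k<l$ and $|b_k|\le2^{k-1}$. The half-spaces $H_k$ and $H_{k+1}$ are close in $L^1(B_{2^k})$, and $\partial H_k$ meets $\overline B_{2^{k-1}}$. Hence
$$|m_{k+1}-m_k|+2^{-k}|b_{k+1}-b_k|\le C(\varepsilon_{k+1}+\varepsilon_{k+2})\le\tfrac12.$$
This gives $|b_{k+1}|\le2^k$, so the induction continues. Summing, we get
$$|m_l-n(t)|+2^{-l}|b_l|\le C(2^{-l}+p_l(t)),$$
which proves (9).

Now take $s<t$ in $J$. The wedge $\{x\cdot n(t)>0\ge x\cdot n(s)\}$ has volume comparable to $8^l|n(s)-n(t)|$ in $B_{2^l}$. Since $E_t\subset E_s$, (9) implies
$$|n(s)-n(t)|+8^{-l}|(E_s\setminus E_t)\cap B_{2^l}|\le C\big(2^{-l}+p_l(s)+p_l(t)\big).\tag{10}$$

**Step 4: the errors decay in the middle of the stack.** Let $t_-<t_+$ be the endpoints of $J$, and put $J_k=(t_-+2^k,\ t_+-2^k)$. Suppose $k\ge3$ and $J_k\neq\emptyset$.

By (7), $\|p_{2k}\|_{L^2}\le Ck$. So there are $s\in(t_-,t_-+2^k)$ and $t\in(t_+-2^k,t_+)$ with
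$$p_{2k}(s)+p_{2k}(t)\le Ck2^{-k/2}.$$
By (10) and (6),
$$\int_{J_k}a_i\le C(k2^{-k/2})^{1/2}\le C2^{-k/5}\qquad(k\le i\le2k).$$
Insert this in (5), using (7) for $i>2k$. We obtain $\int_{J_k}\varepsilon_k^2\le C2^{-k/5}$. Therefore
$$q=\sum_{k\ge3}\varepsilon_k1_{J_k}\quad\text{satisfies}\quad\|q\|_{L^2}\le C.$$

**Step 5: conclusion.** Let $d(t)$ be the distance from $t$ to $\{t_-,t_+\}$, and put $Q=q+(1+d)^{-1}$. Then $\|Q\|_{L^2(J)}\le C$. We claim that
$$|n(s)-n(t)|\le C(Q(s)+Q(t))\qquad(s,t\in J).$$
This is trivial if $\min(d(s),d(t))\le2$. Otherwise take the largest $l$ with $2^{l+1}<\min(d(s),d(t))$. Then $p_l\le q$ at both $s$ and $t$, and the claim follows from (10).

Choose $s\in J$ with $|J|\,Q(s)^2\le\int_JQ^2$. Then $\int_J|n(t)-n(s)|^2dt\le C$. By (8), the proposition holds with $n=n(s)$. ∎

Area-minimizing surfaces are stable, so this proves (a)⇒(b).

## 5. Proof that (b) implies (c)

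This is the standard cutoff argument for Jacobi fields, applied to only one sign of $N_3$. Constants in this section may depend on $\Sigma$.

By (b), there are radii $R_i\to\infty$ and unit vectors $n_i$ with $\int_{\Sigma\cap B_{R_i}}|N-n_i|^2\le CR_i^2$. After passing to a subsequence and possibly reversing the orientation, we have $n_i\cdot e_3\ge0$ and $R_{i+1}\ge2R_i$. The function $v=\max(-N_3,0)$ satisfies $v\le|N-n_i|$, so
$$\int_{\Sigma\cap B_{R_i}}v^2\le CR_i^2.$$

Take cutoffs $\chi_i$ equal to $1$ on $B_{R_i/2}$ and $0$ outside $B_{R_i}$, with $|\nabla\chi_i|\le2/R_i$. Their gradients are supported in essentially disjoint annuli. Hence $f_m=\frac1m\sum_{i=m+1}^{2m}\chi_i$ satisfies $\int v^2|\nabla f_m|^2\le C/m$.

By stability, the quadratic form $\mathcal Q(f)=\int|\nabla f|^2-|A|^2f^2$ is nonnegative on compactly supported Lipschitz functions that vanish on $L$. The Jacobi field $N_3$ vanishes on $L$. Multiplying its equation by $vf_m^2$ gives
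$$\mathcal Q(vf_m)=\int v^2|\nabla f_m|^2\to0.$$
Let $f\in C_c^\infty(\Sigma^\circ)$. For large $m$, the Cauchy–Schwarz inequality for $\mathcal Q$ gives
$$|\mathcal Q(v,f)|^2=|\mathcal Q(vf_m,f)|^2\le\mathcal Q(vf_m)\mathcal Q(f)\to0.$$
So $v$ is a nonnegative Jacobi field. By the strong maximum principle, either $v>0$ on $\Sigma^\circ$ or $v\equiv0$. In the second case $N_3\ge0$, and the same principle gives $N_3>0$ or $N_3\equiv0$. ∎

## 6. Proof that (c) implies (d)

If $N_3\equiv0$, the Gauss map is constant and $\Sigma$ is a half-plane. Otherwise orient $\Sigma$ so that $N_3<0$ on $\Sigma^\circ$.

The Weierstrass data $(g,dh)$ extend across $L$ by Schwarz reflection. We have $|g|<1$ on $\Sigma^\circ$ and $|g|=1$ on $L$. Put $\varphi=dh/g$. The induced length element is $\frac12(1+|g|^2)|\varphi|$, and
$$d\Pi=\tfrac12(\overline\varphi-g^2\varphi).\tag{11}$$
So $\varphi$ is holomorphic without zeros, and $|\varphi|$ is a complete flat metric on $\Sigma$.

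We will use Osserman's lemma [O, §9]: a holomorphic one-form without zeros on a punctured disc, for which every path to the puncture has infinite length, extends meromorphically to the puncture.

**Step 1: global coordinates.** Let $s$ be positively oriented arclength on $L$. Then $dh(\partial_s)=\pm1$. On the inward unit normal to $L$, the form $\varphi$ therefore takes the value $\pm i/g$, which we write as $e^{-i\beta(s)}$. The Hopf lemma for $\log|g|$ gives $\beta'>0$. Let $I=\beta(\mathbb R)$, an open interval.

Consider the flat geodesic leaving $L$ perpendicularly at $s$, with arclength $t$. Along it $\varphi=e^{-i\beta(s)}dt$, so (11) gives
$$\frac d{dt}\operatorname{Re}(e^{-i\beta(s)}\Pi)=\tfrac12\big(1-\operatorname{Re}(g^2e^{-2i\beta(s)})\big)>0\quad\text{in }\Sigma^\circ.\tag{12}$$
The geodesic thus never returns to $L$, and it exists for all $t\ge0$.

The normal exponential map $\mathbb R\times[0,\infty)\to\Sigma$ pulls the flat metric back to
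$$dt^2+(1+t\beta'(s))^2ds^2.\tag{13}$$
This metric is complete, and the map sends boundary to boundary and interior to interior. So it is a covering. Points of $L$ have one preimage, so it is a diffeomorphism.

By (13), the set $\{|s|\le R,\ t\le R,\ |\beta(s)|\le A\}$ has flat area at most $(2+A)R^2$. Logarithmic cutoffs in $\max(|s|,t)$ therefore give compactly supported Lipschitz functions $\chi_m:\Sigma\to[0,1]$ with $\chi_m\to1$ and
$$\int_{\{|\beta|\le A\}}|\nabla\chi_m|^2\to0\quad\text{for every }A.\tag{14}$$
By conformal invariance, this also holds in the induced metric.

**Step 2: $\Sigma^\circ$ is a multivalued graph.** Let $\mathcal P=\{(r,\theta):r>0,\ \theta\in\mathbb R\}$ be the universal cover of $\mathbb C\setminus\{0\}$, with its flat metric. By (12), $\Pi$ has a continuous argument $\theta$ on $\Sigma^\circ$ satisfying
$$|\theta-\beta(s)|<\pi/2.\tag{15}$$
So $\Sigma^\circ$ lifts to a connected, properly embedded surface $\widetilde\Sigma\subset\mathcal P\times\mathbb R$.

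This space is diffeomorphic to $\mathbb R^3$, so $\widetilde\Sigma$ separates it, and $N$ points into one fixed side. Consecutive crossings of a vertical line would have opposite signs of $N_3$. Hence each vertical line meets $\widetilde\Sigma$ at most once, and $\widetilde\Sigma$ is the graph of a function $u$ on an open set $\Omega\subset\mathcal P$.

By (11), $\Pi=t(e^{i\beta(s)}+O(t))$ near $L$. So $(s,t)\mapsto(r,\theta)$ is a local diffeomorphism up to $t=0$. In particular, for each $\theta\in I$ we have $(r,\theta)\in\Omega$ for all small $r$.

**Step 3: if $|I|\le2\pi$, then $\Sigma$ is similar to $\mathcal E$.** The double of $\Sigma$ is simply connected. It is parabolic by (14), so it is conformally $\mathbb C$. On it, $\{|g|=1\}=L$, and $g|_L$ is injective with nonzero derivative. By Picard's theorem, $g$ is rational of degree one.

After an affine change of coordinate and a rotation about $L$, we have
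$$\Sigma=\{\operatorname{Im}z\ge0\},\qquad g=\frac{z-i}{z+i}.$$
The form $dh/(1+z^2)$ is holomorphic and has no zeros in $\mathbb C$. By completeness and Osserman's lemma, $dh$ is meromorphic at infinity. So $dh=c(1+z^2)\,dz$, where $c$ is real because $dh$ is real along $L$. These are the data of $\mathcal E$, up to similarity.

**Step 4: if $|I|>2\pi$, the separation between sheets is constant.** By Step 2, the open set
$$U=\{(r,\theta)\in\Omega:(r,\theta+2\pi)\in\Omega\}$$
is nonempty. On $U$ put $u_1=u$, $u_2(r,\theta)=u(r,\theta+2\pi)$ and $w=u_2-u_1$. Embeddedness gives $w\ne0$ everywhere.

Let $P_1,P_2:U\to\Sigma^\circ$ be the two graph maps. Put
$$W_j=\sqrt{1+|\nabla u_j|^2},\qquad Y=\frac{\nabla u_2}{W_2}-\frac{\nabla u_1}{W_1}.$$
Then $\operatorname{div}Y=0$. We use the classical identity underlying uniqueness theorems for minimal graphs, as in [CK]:
$$Y\cdot\nabla w=\tfrac12(W_1+W_2)|N\circ P_2-N\circ P_1|^2\ge\tfrac12(W_1+W_2)|Y|^2.$$
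Let $f$ be Lipschitz with compact support in $U$. Testing $\operatorname{div}Y=0$ with $f^2/w$ and applying Cauchy–Schwarz gives
$$\int_Uf^2\,\frac{Y\cdot\nabla w}{w^2}\le8\int_U\frac{|\nabla f|^2}{W_1+W_2}.\tag{16}$$

Let $\gamma:\mathcal P\to[0,1]$ be Lipschitz with compact support, and take
$$f=\gamma\,(\chi_m\circ P_1)(\chi_m\circ P_2).$$
The part of $\operatorname{supp}\chi_m$ lying over a compact subset of $\mathcal P$ is compact in $\Sigma^\circ$. So $f$ has compact support in $U$. Moreover,
$$\frac{|\nabla(\chi_m\circ P_j)|^2}{W_j}\le W_j\,|\nabla^\Sigma\chi_m|^2\circ P_j,$$
and $W_j$ is the area density of the graph. By (14) and (15), the terms in (16) containing $\nabla\chi_m$ tend to zero as $m\to\infty$. Fatou's lemma gives
$$\int_U\gamma^2\,\frac{Y\cdot\nabla w}{w^2}\le C\int_{\mathcal P}|\nabla\gamma|^2.$$

The coordinate $\log r+i\theta$ identifies $\mathcal P$ conformally with $\mathbb C$. We can therefore let $\gamma\to1$ with energy tending to zero. Thus $Y\cdot\nabla w=0$, which forces $\nabla w=0$.

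So $w$ equals a constant $c\ne0$ on an open set. By analytic continuation, $\widetilde\Sigma$ is invariant under
$$(r,\theta,x_3)\mapsto(r,\theta+2\pi,x_3+c).$$
Hence $\Sigma$ is invariant under translation by $ce_3$, and this translation increases $\beta$ by $2\pi$.

**Step 5: the periodic surfaces.** By (13), the quotient $\Sigma/\langle ce_3\rangle$ is a complete flat annulus with one compact boundary curve and quadratic area growth. It is therefore conformally $\{0<|\zeta|\le1\}$.

The bounded function $g$ extends across $\zeta=0$. It has modulus one and winding number one on the unit circle, so it is an automorphism of the disc. After rotating $\zeta$ and rotating space about $L$,
$$g=\frac{\zeta-a}{1-a\zeta},\qquad0\le a<1.$$
By Osserman's lemma, $\varphi$ is meromorphic at $0$, and so is $dh=g\varphi$. Compare $dh$ with
$$dh_a=\frac{(\zeta-a)(1-a\zeta)}{i\zeta^2}\,d\zeta.$$
Both forms are real along the unit circle, and they have the same zeros in $0<|\zeta|\le1$. By reflection, $dh/dh_a$ is a rational function with no zeros or poles in $\mathbb C\setminus\{0\}$. It is thus a monomial. Being real on the unit circle, it is a real constant.

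Substituting $\zeta=e^{iz}$ gives (2) up to this constant. So $\Sigma$ is similar to $\Sigma_\sigma$ with $\sigma=2\arctan a$. ∎

## 7. Completion of the proof

It remains to prove (d)⇒(a). This is clear for the half-plane. For $\Sigma_\sigma$ it is Theorem A, and for $\mathcal E$ it is White's theorem [W]. This proves Theorem B. ∎

The smoothness and embeddedness assumed in (a) are no restriction.

**Corollary.** *Let $T$ be an area-minimizing locally integral $2$-current in $\mathbb R^3$ whose boundary is $L$ with multiplicity one. Then the component of $\operatorname{spt}T$ containing $L$ is a plane or one of the surfaces in (d). Any other component is a plane.*

*Proof.* Away from $L$, the support is a smooth embedded minimal surface by interior regularity. By Hardt and Simon [HS], near $L$ it is either a smooth surface with boundary $L$ or a smooth minimal surface containing $L$.

In the first case, the component containing $L$ has multiplicity one, and Theorem B applies. In the second case, the multiplicities on the two sides of $L$ are nonzero and differ by one, so they have the same sign. Thus every component without boundary, taken with multiplicity one, is a properly embedded area-minimizing boundary in $\mathbb R^3$. It is therefore a plane [G]. ∎
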